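\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\title{Approximating Hypercontractive Norms within $n^{\varepsilon}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\sos}{\mathrm{SOS}}
\newcommand{\as}{\mathrm{as}}
\newcommand{\val}{\mathrm{val}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}

\begin{document}
\maketitle

\begin{abstract}
For a real matrix $A$ with $n$ columns and an even integer $p$, we study the hypercontractive norm
\[ \norm{A}_{2\mapsto p}=\max_{x\ne 0}\frac{\norm{Ax}_p}{\norm{x}_2}. \]
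The best approximation factor known in polynomial time was $n^{1/4-1/(2p)}$. We achieve $n^{\eps}$, for every fixed $\eps>0$ and with no assumption on $A$. This answers a question of Hopkins and Tiegel.

The result comes from a theorem about all tensors: the sum-of-squares relaxation of the spectral norm, at a constant degree, is at most $n^{\eps}$ times the growth rate of that norm under tensor powers. The theorem also leads to a polynomial time algorithm that estimates the spectral norm of any order-$k$ tensor within $O(n^{(k-2)/4+\eps})$. This halves the previous exponent and reaches the conjectured threshold for random tensors. We give further applications to the best separable state problem and to robust mean estimation.

Finally, we give evidence that the parity of $p$ matters. For $2<p<4$, an $n^\eps$ approximation for every $\eps$ would detect planted sparse vectors in a range where this is believed to be hard.
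\end{abstract}

\section{Introduction}
For $A\in\rr^{m\times n}$ and $p,q\ge1$, let $\norm{A}_{q\mapsto p}=\max_{x\neq0}\norm{Ax}_p/\norm{x}_q$. Much is known about this quantity when $p\le q$. It has a constant factor approximation if $p\le 2\le q$ \cite{Nes98}. For $2<p\le q$ and the dual range, Bhaskara and Vijayaraghavan \cite{BV11} proved hardness within almost polynomial factors. They left open the \emph{hypercontractive} range $q<p$, and suggested that it would shed light on problems such as small set expansion.

The central case has turned out to be $q=2$ with $p$ even. The $2\mapsto p$ norm measures how concentrated a vector in a subspace can be. It is closely tied to small set expansion and to optimization over unentangled quantum states \cite{BBH12}. If the rows of $A$ are data points, it gives their largest $p$th moment in any direction.

\paragraph{Known algorithms.}
A spectral bound approximates $\norm{A}_{2\mapsto4}$ within $n^{1/4}$. The method of Guth, Maldague and Urschel \cite{GMU25}, combined with sparsification, gives $n^{1/6}$. Hopkins and Tiegel \cite{HT26} obtained $n^{1/8}$, and $n^{1/4-1/(2p)}$ for every even $p$. They asked whether $n^\eps$ is possible in polynomial time for every $\eps>0$. Constant factors for $p=4$ are known in time $\exp(\widetilde O(\sqrt m))$ \cite{BBH12,JWX26}.

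Raising the norm to the power $p$ gives a special case of maximizing a form of degree $k$ on the unit sphere. For that problem the best polynomial time factor has been $n^{(k-2)/2}$, up to logarithms \cite{HLZ10,So11,BGG17}.

\paragraph{The hardness front.}
Under the Exponential Time Hypothesis, no polynomial time algorithm approximates the $2\mapsto4$ norm within $\exp((\log n)^c)$ for any $c<1/2$ \cite{BBH12}. The sum-of-squares hierarchy needs degree $\widetilde\Omega(1/\eps)$ to reach the factor $n^\eps$ \cite{HNW19,HT26}.

\subsection{Our Results}

\paragraph{Hypercontractive norms.}
For every even $p$ and every $\eps>0$, we approximate $\norm{A}_{2\mapsto p}$ within $n^\eps$ in deterministic polynomial time (Theorem~\ref{thm:matrix}). The factor does not depend on the number of rows, and we also find a vector that attains it. We obtain a similar estimate for the $4/3\mapsto4$ norm (Theorem~\ref{thm:fourthirds}).

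Both results follow from Theorem~\ref{thm:main}. For every tensor $T\in(\rr^n)^{\otimes k}$, the sum-of-squares relaxation of some degree $\Delta(k,\eps)$ satisfies
\begin{equation}\label{eq:headline}
\norm{T}\;\le\;\sos_\Delta(T)\;\le\; n^\eps\cdot\sup_{t\ge1}\norm{T^{\otimes t}}^{1/t},
\end{equation}
where $\norm{\cdot}$ is the spectral norm. Thus a spectral norm that multiplies under tensor powers can be approximated within $n^\eps$. Multiplicativity was used in \cite{BV11} to amplify hardness. Here it gives an algorithm.

\paragraph{General tensors.}
We estimate the spectral norm of any order-$k$ tensor within $O(n^{(k-2)/4+\eps})$ in polynomial time (Theorem~\ref{thm:tensor}). A Gaussian tensor has norm $\Theta(\sqrt n)$. So an exponent below $(k-2)/4$ would detect a planted rank one spike polynomially weaker than $n^{k/4}$, which is the conjectured threshold for tensor PCA \cite{RM14,HKP17}.

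\paragraph{Applications.}
For an arbitrary measurement on $\cc^n\otimes\cc^n$, we distinguish in polynomial time between the case that some product state is accepted with probability at least $1/2$ and the case that all are accepted with probability at most $n^{-\eps}$ (Theorem~\ref{thm:bss}). We also estimate the mean of data with bounded $p$th moments and a $\delta$ fraction of outliers, with error $O(n^\eps\delta^{1-1/p})$ (Theorem~\ref{thm:robust}). This is within $O(n^\eps)$ of the statistical optimum.

\medskip\noindent\emph{Techniques.}
Suppose two independent copies of a solution to the relaxation overlap no more than two random unit vectors do. Then Cauchy--Schwarz bounds its value by a normalized Frobenius norm of $T$, and that quantity is attained by real vectors for $T\otimes T$.

In general the overlap is heavy tailed. A tensor power of the solution then has unusually large mass on some small subspace. Projecting onto this subspace can lose a polynomial factor in value, which we cannot afford directly. We therefore perform the projections in a fixed order, starting with those that save the most dimension per unit of value. Summation by parts shows that the Frobenius bound is already nearly tight at the moment when the value is largest.

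\paragraph{Comparison with previous work.}
The table lists polynomial time guarantees, ignoring constants and logarithms.
\begin{center}
\begin{tabular}{|l|c|c|}
\hline
Problem & Previous work & This paper\\
\hline\hline
$2\mapsto4$ norm & $n^{1/8}$ \cite{HT26} & $n^\eps$\\
$2\mapsto p$ norm, $p$ even & $n^{1/4-1/(2p)}$ \cite{HT26} & $n^\eps$\\
Spectral norm, order $k$ & $n^{(k-2)/2}$ \cite{HLZ10,So11} & $n^{(k-2)/4+\eps}$\\
Robust mean, error over optimum & $n^{1/4-1/(2p)}$ \cite{HT26} & $n^\eps$\\
\hline
\end{tabular}
\end{center}

\paragraph{Discussion and open questions.}
Our degree $\Delta$ is doubly exponential in a power of $k/\eps$, far above the known lower bound. So we get no constant factor approximation in quasi-polynomial time, and the Small Set Expansion Hypothesis is unaffected. For general tensors and measurements we estimate the optimum but do not find a solution of matching value. Finding one remains open.

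\subsection{Related work.}
We use the pseudo-expectation view of rounding from \cite{BBH12,BKS14}. Choosing by pigeonhole a scale at which a monotone quantity stalls is familiar from global correlation rounding \cite{BRS11}. Using a projector as an entangled input for two copies of a tensor is a device from \cite{HW08}. Multiplicativity of $q\mapsto p$ norms for $q\le p$ is classical \cite{Bec75}. For best separable state with perfect completeness and constant gap, time $\exp(\widetilde O(\sqrt n))$ is known \cite{BKS17,JWX26}.

Section~\ref{sec:tensors} uses the canonical form of matrix product states \cite{Vid03}, normalized as in Pisier's operator Hilbert space \cite{Pis96}. Its last lemma follows the pattern of de Finetti arguments in \cite{Kal88,BPH15}.

\subsection{Paper Outline}
Section~\ref{sec:algo} proves \eqref{eq:headline}, and Section~\ref{sec:matrix} deduces the results on matrices. Section~\ref{sec:tensors} treats general tensors and measurements, and no other section depends on it. Section~\ref{sec:robust} contains the application to statistics, and Section~\ref{sec:hard} discusses exponents that are not even.

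\section{Notation and Simplifications}\label{sec:notation}

Throughout, $n,k\ge2$. Unmarked norms are Euclidean for vectors and operator norms for linear maps, and $\norm{\cdot}_F$ is the Frobenius norm. We identify $T\in(\rr^n)^{\otimes k}$ with a $k$-linear form, and $\norm{T}$ is its maximum on unit vectors. The power $T^{\otimes t}$ is again a $k$-linear form, with arguments in $(\rr^n)^{\otimes t}$. We call the $t$ factors of this space \emph{sites}, and put
\[ \norm{T}_\as=\sup_{t\ge1}\norm{T^{\otimes t}}^{1/t}\le\norm{T}_F. \]

A \emph{pseudo-expectation} of even degree $\Delta$ is a linear functional $\pE$ on real polynomials of degree at most $\Delta$, with $\pE1=1$ and $\pE g^2\ge0$ whenever $\deg g\le\Delta/2$. Our variables are vectors $x_1,\dots,x_k\in\rr^n$. We call $\pE$ \emph{feasible} if $\pE\norm{x_j}^{2\ell}\le1$ for all $j$ and all $2\ell\le\Delta$. Define
\[ \sos_\Delta(T)=\max\{\pE\,T(x_1,\dots,x_k):\ \pE\text{ feasible}\}\ \ge\ \norm{T}. \]
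This is a semidefinite program of size $(kn)^{O(\Delta)}$. It can be solved to exponentially small relative error in polynomial time, and we ignore that error.

A \emph{polynomial vector} is a vector whose entries are polynomials in the variables. Let $\kappa$ be the least power of two with $\kappa\ge k$. The following standard facts hold whenever the degree allows.
\begin{itemize}
\item[(F1)] $(\pE\ip{X,Y})^2\le\pE\norm{X}^2\cdot\pE\norm{Y}^2$. In particular, $\pE g^\ell\ge(\pE g)^\ell$ if $\ell$ is a power of two.
\item[(F2)] For at most $\kappa$ polynomials $g_j$, we have $|\pE\prod_jg_j|\le\prod_j(\pE g_j^\kappa)^{1/\kappa}$. This is (F1) applied repeatedly.
\item[(F3)] The functional $\pE\otimes\pE$ on two copies of the variables also satisfies (F1) and (F2), because its moment matrix is a tensor product of positive semidefinite matrices.
\item[(F4)] If $g$ and $g'-g$ are sums of squares, then so is $g'^\ell-g^\ell$.
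\end{itemize}

\section{An Iterative Rounding Algorithm}\label{sec:algo}

We round a pseudo-expectation to a tuple of subspaces.

\begin{theorem}\label{thm:main}
For every $k\ge2$ and $\eps\in(0,1]$ there is $\Delta=\exp\exp(\mathrm{poly}(k/\eps))$ with the following property. For every $T\in(\rr^n)^{\otimes k}$ and every feasible $\pE$ of degree $\Delta$, there are $t\le\Delta$ and nonzero subspaces $E_1,\dots,E_k\subseteq(\rr^n)^{\otimes t}$ such that the restriction $S$ of $T^{\otimes t}$ to $E_1\times\dots\times E_k$ satisfies
\begin{equation}\label{eq:main}
\pE\,T(x_1,\dots,x_k)\le n^\eps\Bigg(\frac{\norm{S}_F}{\prod_j(\dim E_j)^{1/4}}\Bigg)^{1/t}.
\end{equation}
Consequently $\sos_\Delta(T)\le n^\eps\norm{T}_\as$.
\end{theorem}

To see the consequence, read the orthogonal projector $\Pi_j$ onto $E_j$ as a vector on $2t$ sites. Its length is $(\dim E_j)^{1/2}$, so
\begin{equation}\label{eq:projectors}
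\norm{S}_F^2=T^{\otimes2t}(\Pi_1,\dots,\Pi_k)\le\norm{T}_\as^{2t}\prod_j(\dim E_j)^{1/2}.
\end{equation}
In proving \eqref{eq:main} we may assume that $\pE\,T(x_1,\dots,x_k)>0$.

\subsection{Algorithm description}

A \emph{stage} consists of an integer $t$, nonzero subspaces $E_1,\dots,E_k\subseteq(\rr^n)^{\otimes t}$, and polynomial vectors $X_j$ with values in $E_j$. We write $S$ for the restriction of $T^{\otimes t}$ to these subspaces, and require $\val:=\pE\,S(X_1,\dots,X_k)>0$. The algorithm gradually strengthens the following property of the $X_j$.

\begin{defn}
Let $\theta\in[0,1]$, and let $M$ be a power of two. A polynomial vector $X$ in $E$ is \emph{$(\theta,M)$-spread} if, for every power of two $\ell$ with $1\le\ell\le M$ and every nonzero orthogonal projector $P$ on $E^{\otimes\ell}$,
\[ \pE\norm{PX^{\otimes\ell}}^2\le\Big(\frac{\rank P}{(\dim E)^\ell}\Big)^{\theta/2}. \]
\end{defn}

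Taking $P$ to be the identity gives $\pE\norm{X}^{2\ell}\le1$. If $s\le M$ is a power of two, then $X^{\otimes s}$ is $(\theta,M/s)$-spread in $E^{\otimes s}$.

\paragraph{Parameters.}
Put $\eta=\eps/k$. Let $\theta_0=0$ and $\theta_u=\min\{1,\eta(1+\eta)^{u-1}\}$ for $u\ge1$. Let $u_*$ be the first index with $\theta_{u_*}=1$. The algorithm makes $I=ku_*$ steps. Put
\[ \gamma=\frac{\eps\eta}{10I},\qquad R=\Big\lceil\frac{k+3}{\gamma}\Big\rceil,\qquad M_I=\kappa,\qquad M_{i-1}=M_i^{R+1}. \]
Let $t_0$ be the least power of two such that $\log_2(1+t)\le\gamma t$ for all $t\ge t_0$. By Bernoulli's inequality,
\begin{equation}\label{eq:logs}
1+t\log_2n\le(1+t)^{\log_2n}\le n^{\gamma t}\qquad(t\ge t_0).
\end{equation}

\paragraph{The iteration.}
Stage $0$ has $t=t_0$, $E_j=(\rr^n)^{\otimes t_0}$ and $X_j=x_j^{\otimes t_0}$. These vectors are $(0,M_0)$-spread. We make passes $u=1,\dots,u_*$, and in each pass we update $j=1,\dots,k$ in turn. If the update of $j$ in pass $u$ is the $i$th step overall, it uses $\theta'=\theta_u$ and $M=M_i$, and proceeds as follows.

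\begin{enumerate}
\item Let $Z=S(X_1,\dots,X_{j-1},\,\cdot\,,X_{j+1},\dots,X_k)$, a polynomial vector in $E_j$. Thus $\val=\pE\ip{Z,X_j}$.

\item Flatten $S$ to a linear map $S_j:\bigotimes_{l\ne j}E_l\to E_j$, and let $\Omega=S_jS_j^T$. Number an orthonormal eigenbasis of $\Omega$ by $1,2,\dots$ in order of decreasing eigenvalue. Split $E_j$ into blocks, spanned by the eigenvectors with indices in $[2^\beta,2^{\beta+1})$ for $\beta=0,1,\dots$. Choose the block $G$ that maximizes $\pE\ip{\Pi_GZ,X_j}$, and put $W=\Pi_GZ$.

\item For powers of two $\ell$, define
\[ \phi(\ell)=\max_P\Big(\frac{\pE\norm{PW^{\otimes\ell}}^2}{(\rank P)^{\theta'/2}}\Big)^{1/(2\ell)}, \]
where $P$ ranges over nonzero orthogonal projectors on $G^{\otimes\ell}$. Choose $s\in\{1,M,\dots,M^{R-1}\}$ to minimize $\phi(sM)/\phi(s)$, and let $P$ attain $\phi(s)$.

\item The new stage has $t'=st$. For $l\ne j$ it has $E_l'=E_l^{\otimes s}$ and $X_l'=X_l^{\otimes s}$. Finally,
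\[ E_j'=\mathrm{range}(P),\qquad X_j'=\frac{PW^{\otimes s}}{(n^{\gamma t}\phi(s))^s\,(\rank P)^{\theta'/4}}. \]
\end{enumerate}
The output is the stage with the largest right hand side in \eqref{eq:main}.

In step 3, the best projector of each rank is given by the top eigenvectors of $\pE\,W^{\otimes\ell}(W^{\otimes\ell})^T$. So the algorithm needs only arithmetic and spectral decompositions of matrices of size $n^{O(\Delta)}$.

Every $X_j$ has degree at most $t_0(kM_0)^I$. The analysis applies $\pE$ only in degrees up to $\Delta:=2\kappa M_0t_0(kM_0)^I$. Since $M_0=\kappa^{(R+1)^I}$, this has the size stated in the theorem.

\subsection{Analyzing the Algorithm}

With logarithms to base $n$, we attach four numbers to a stage:
\[ v=\frac{\log\val}{t},\qquad f=\frac{\log\norm{S}_F}{t},\qquad h=\frac1{4t}\sum_j\log\dim E_j,\qquad r=f-h. \]
A subscript will indicate the number of the stage. By (F1), $\pE\,T(x_1,\dots,x_k)\le n^{v_0}$. Our goal is therefore to find a stage with $r\ge v_0-\eps$. The first lemma shows that $v$ cannot be much larger than $r$ at the end.

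\begin{lemma}\label{lem:end}
If $t\ge t_0$ and every $X_j$ is $(1,\kappa)$-spread, then $v\le r+k\gamma/4$.
\end{lemma}
\begin{proof}
Fix $j$, and let $D_j=\dim E_j$ and $\ell=\kappa/2$. Let $\lambda_1\ge\lambda_2\ge\dots\ge0$ be the eigenvalues of $\rho=\pE\,X_j^{\otimes\ell}(X_j^{\otimes\ell})^T$. Projecting onto the top $i$ eigenvectors gives $i\lambda_i\le(i/D_j^\ell)^{1/2}$. Let $Y_j$ denote $X_j$ in a second copy of the variables. By \eqref{eq:logs},
\[ (\pE\otimes\pE)\ip{X_j,Y_j}^\kappa=\norm{\rho}_F^2\le\frac{1+\ell\ln D_j}{D_j^\ell}\le\Big(\frac{n^{\gamma t}}{D_j}\Big)^{\kappa/2}. \]
Now (F2) and (F3) give
\[ \norm{\pE\,X_1\otimes\dots\otimes X_k}_F^2=(\pE\otimes\pE)\prod_j\ip{X_j,Y_j}\le\prod_j\Big(\frac{n^{\gamma t}}{D_j}\Big)^{1/2}. \]
The claim follows from $\val\le\norm{S}_F\,\norm{\pE\,X_1\otimes\dots\otimes X_k}_F$.
\end{proof}

The next lemma describes one update. Roughly, it says that $v-\theta r$ does not decrease.

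\begin{lemma}\label{lem:step}
Consider an update of $j$ with parameters $\theta'$ and $M\ge\kappa$, at a stage with $t\ge t_0$ and $f-v\le k/4+1$. Suppose that $X_j$ is $(\theta,1)$-spread and that the other $X_l$ are $(0,M^{R+1})$-spread. Then $X_j'$ is $(\theta',M)$-spread, and there are $a,b\ge0$ with
\[ h'=h-a-b,\qquad f'\le f-2b,\qquad v'\ge v+\theta a-\theta'b-2\gamma. \]
In particular, $r'\le r+a-b$ and $f'-v'\le f-v+2\gamma$.
\end{lemma}
\begin{proof}
Let $D=\dim E_j$, let $D_1=2^\beta$ be the first index of the block $G$, and let $D_2=(\rank P)^{1/s}$. Then $D_2\le\dim G\le D_1\le D$. Put
\[ a=\frac1{4t}\log\frac D{D_1},\qquad b=\frac1{4t}\log\frac{D_1}{D_2}. \]
The formula for $h'$ is immediate.

\emph{The Frobenius norm.} Since $\tr\Omega=\norm{S}_F^2$, the eigenvalues of $\Omega$ on $G$ are at most $\norm{S}_F^2/D_1$. Hence
\[ \norm{S'}_F^2=\tr(P\,\Omega^{\otimes s})\le\big(\norm{S}_F^2D_2/D_1\big)^s, \]
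which says that $f'\le f-2b$.

\emph{The length of $W$.} By \eqref{eq:logs} there are at most $n^{\gamma t}$ blocks. Let $w^2=\pE\norm{W}^2$. By (F1) and the spreadness of $X_j$,
\begin{equation}\label{eq:w}
n^{-\gamma t}\,\val\le\pE\ip{W,\Pi_GX_j}\le w\,(D_1/D)^{\theta/4}.
\end{equation}

\emph{The choice of $s$.} For a projector $Q$ on $G^{\otimes\ell}$ we have $\norm{(Q\otimes Q)W^{\otimes2\ell}}^2=\norm{QW^{\otimes\ell}}^4$. So (F1) shows that $\phi(2\ell)\ge\phi(\ell)$. Taking the identity projector and using \eqref{eq:w},
\begin{equation}\label{eq:phi}
\phi(1)\ge wD_1^{-\theta'/4}\ge\val\cdot n^{-\gamma t-t/4}.
\end{equation}
For an upper bound, note that $\norm{S}_F^2\prod_{l\ne j}\norm{X_l}^2-\norm{W}^2$ is a sum of squares. With $\ell=M^R$, facts (F4) and (F2) give
\[ \pE\norm{W}^{2\ell}\le\norm{S}_F^{2\ell}\prod_{l\ne j}\big(\pE\norm{X_l}^{2\ell\kappa}\big)^{1/\kappa}\le\norm{S}_F^{2\ell}, \]
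because $\ell\kappa\le M^{R+1}$. Thus $\phi(M^R)\le\norm{S}_F$, and
\[ \phi(M^R)/\phi(1)\le n^{t(f-v+\gamma+1/4)}\le n^{t(k+3)}. \]
The left side is the product of the $R$ ratios compared in step 3. Therefore $\phi(sM)\le n^{\gamma t}\phi(s)$.

\emph{Spreadness.} Let $\ell\le M$ be a power of two, and let $Q$ be a nonzero projector on $(E_j')^{\otimes\ell}\subseteq G^{\otimes s\ell}$. Since $\phi(s\ell)\le\phi(sM)\le n^{\gamma t}\phi(s)$,
\[ \pE\norm{Q(X_j')^{\otimes\ell}}^2\le\frac{\phi(s\ell)^{2s\ell}(\rank Q)^{\theta'/2}}{(n^{\gamma t}\phi(s))^{2s\ell}(\rank P)^{\ell\theta'/2}}\le\Big(\frac{\rank Q}{(\rank P)^\ell}\Big)^{\theta'/2}. \]

\emph{The value.} The vector $X_j'$ lies in the range of $P$, so $\val'=\pE\ip{Z^{\otimes s},X_j'}=\pE\ip{PW^{\otimes s},X_j'}$. Also $\pE\norm{PW^{\otimes s}}^2=\phi(s)^{2s}(\rank P)^{\theta'/2}$. Using $\phi(s)\ge\phi(1)$, \eqref{eq:phi} and \eqref{eq:w}, we get
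\[ (\val')^{1/s}=n^{-\gamma t}\phi(s)D_2^{\theta'/4}\ge n^{-\gamma t}w\Big(\frac{D_2}{D_1}\Big)^{\theta'/4}\ge n^{-2\gamma t}\,\val\,\Big(\frac D{D_1}\Big)^{\theta/4}\Big(\frac{D_2}{D_1}\Big)^{\theta'/4}. \]
This is the bound on $v'$.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{thm:main})]
If $v_0\le r_0$, stage $0$ has the required property. Otherwise $f_0-v_0<h_0=k/4$.

By induction, Lemma~\ref{lem:step} then applies to every step of pass $u$, with $\theta=\theta_{u-1}$. Indeed, $f-v$ grows by at most $2\gamma I\le1$ in total. Moreover, a vector that is not updated in step $i$ keeps its spreadness parameter at level $M_i$, since $sM_i\le M_{i-1}$.

Let $a_i,b_i$ be the numbers given by the lemma in step $i$. Since $h\ge0$ at all times,
\begin{equation}\label{eq:budget}
\sum_ib_i\le h_0=k/4.
\end{equation}
In the first pass $\theta'=\eta$, so
\begin{equation}\label{eq:first}
v_0\le v_k+\eta k/4+2k\gamma.
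\end{equation}
In a step $i>k$ we have $\eta\le\theta\le1$ and $\theta'\le(1+\eta)\theta$. Put $c_i=1/\theta$, so that $c_{k+1}\ge\dots\ge c_I\ge1$. Dividing the bound on $v'$ by $\theta$ gives
\begin{equation}\label{eq:exchange}
r_i-r_{i-1}\le a_i-b_i\le c_i(v_i-v_{i-1})+\eta b_i+2\gamma/\eta.
\end{equation}

Let $i_*$ maximize $v_i$ over $k\le i\le I$, and put $d_i=v_i-v_{i_*}\le0$. If $i_*<I$, summation by parts gives
\[ \sum_{i=i_*+1}^Ic_i(d_i-d_{i-1})=c_Id_I+\sum_{i=i_*+1}^{I-1}(c_i-c_{i+1})d_i\le d_I. \]
Summing \eqref{eq:exchange} over $i>i_*$ and using \eqref{eq:budget}, we obtain
\[ r_I-r_{i_*}\le v_I-v_{i_*}+\eta k/4+2\gamma I/\eta. \]
This also holds if $i_*=I$. Lemma~\ref{lem:end} applies to the last stage, so $v_I\le r_I+k\gamma/4$. Together with \eqref{eq:first} and $v_k\le v_{i_*}$, this yields
\[ v_0\le r_{i_*}+\frac{\eta k}2+\frac{2\gamma I}\eta+\frac{9k\gamma}4\le r_{i_*}+\frac\eps2+\frac{5\gamma I}{\eta}=r_{i_*}+\eps.\qedhere \]
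\end{proof}

\section{Approximating matrix norms}\label{sec:matrix}

We need the usual proof of multiplicativity in a form that produces a vector. Let $A\in\rr^{m\times n}$ have rows $a_1,\dots,a_m$. For $Y\in(\rr^n)^{\otimes t}$, define a set $\mathcal C(Y)\subseteq\rr^n$ as follows. Leave one site free, contract each earlier site with a standard basis vector, and contract each later site with a row of $A$. There are at most $t(m+n)^{t-1}$ such vectors.

\begin{lemma}\label{lem:mult}
Let $1\le q\le p<\infty$. If $\norm{Ax}_p\le\alpha\norm{x}_q$ for all $x\in\mathcal C(Y)$, then $\norm{A^{\otimes t}Y}_p\le\alpha^t\norm{Y}_q$.
\end{lemma}
\begin{proof}
The case $t=1$ is the hypothesis. For $t>1$, write $Y=\sum_le_l\otimes Y_l$ and $y_l=A^{\otimes(t-1)}Y_l$. For $J\in[m]^{t-1}$, the vector $x_J=(y_{l,J})_{l\le n}$ belongs to $\mathcal C(Y)$. By the triangle inequality in $\ell_{p/q}$,
\[ \norm{A^{\otimes t}Y}_p^p=\sum_J\norm{Ax_J}_p^p\le\alpha^p\sum_J\Big(\sum_l|y_{l,J}|^q\Big)^{p/q}\le\alpha^p\Big(\sum_l\norm{y_l}_p^q\Big)^{p/q}. \]
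Since $\mathcal C(Y_l)\subseteq\mathcal C(Y)$, induction gives $\norm{y_l}_p\le\alpha^{t-1}\norm{Y_l}_q$.
\end{proof}

\begin{theorem}\label{thm:matrix}
Fix an even integer $p\ge2$ and $\eps>0$. Given a rational $m\times n$ matrix $A$, one can compute in deterministic polynomial time a number $U$ with
\[ \norm{A}_{2\mapsto p}\le U\le n^\eps\norm{A}_{2\mapsto p}. \]
With polynomially many further arithmetic operations and spectral decompositions, one can find a unit vector $x$ with $\norm{Ax}_p\ge n^{-\eps}\norm{A}_{2\mapsto p}$.
\end{theorem}
\begin{proof}
We may assume $\eps\le1$ and $A\neq0$. Let $T=\sum_ia_i^{\otimes p}$ and $U=\sos_\Delta(T)^{1/p}$. Since $p$ is even, $T(x,\dots,x)=\norm{Ax}_p^p$, and so $U\ge\norm{A}_{2\mapsto p}$.

Apply Theorem~\ref{thm:main} to an optimal $\pE$, and let $\Pi_1,\dots,\Pi_p$ be the resulting projectors, read as vectors on $2t$ sites. Let $\alpha$ be the largest ratio $\norm{Ax}_p/\norm{x}_2$ among the nonzero $x\in\bigcup_j\mathcal C(\Pi_j)$. By the identity in \eqref{eq:projectors}, H\"older's inequality and Lemma~\ref{lem:mult},
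\[ \norm{S}_F^2=\sum_{J\in[m]^{2t}}\prod_{j=1}^p(A^{\otimes2t}\Pi_j)_J\le\prod_j\norm{A^{\otimes2t}\Pi_j}_p\le\alpha^{2tp}\prod_j(\dim E_j)^{1/2}. \]
Now \eqref{eq:main} gives $U^p\le n^\eps\alpha^p$. Both claims follow, since $\alpha\le\norm{A}_{2\mapsto p}$ and $\alpha$ is attained on a list of polynomial size.
\end{proof}

\begin{theorem}\label{thm:fourthirds}
For every $\eps>0$, the norm $\norm{A}_{4/3\mapsto4}$ can be approximated within $(m+n)^\eps$ in polynomial time.
\end{theorem}
\begin{proof}
Pad $A$ with zeros so that it is square, say $n\times n$, and let $\alpha=\norm{A}_{4/3\mapsto4}$. Write $D_u$ for the diagonal matrix with diagonal $u$. By H\"older's inequality and its equality case, $\alpha$ is the maximum of $\norm{D_uAD_{u'}}$ over $\norm{u}_4=\norm{u'}_4=1$. For $\ell=\lceil1/\eps\rceil$, define
\[ T(w_1,\dots,w_{2\ell})=\tr\big(D_{w_1}AD_{w_2}A^T\cdots D_{w_{2\ell-1}}AD_{w_{2\ell}}A^T\big). \]
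Taking the $w_j$ to be alternately the entrywise squares of an optimal $u$ and $u'$ shows that $\norm{T}\ge\alpha^{2\ell}$. Splitting each $D_{w}$ into two copies of $D_{|w|^{1/2}}$ and a sign matrix shows that $\norm{T}\le n\alpha^{2\ell}$.

The tensor $T^{\otimes t}$ arises in the same way from $A^{\otimes t}$, whose $4/3\mapsto4$ norm is at most $\alpha^t$ by Lemma~\ref{lem:mult}. Hence $\norm{T}_\as\le n\alpha^{2\ell}$. Theorem~\ref{thm:main}, with error exponent $1$, gives $\alpha\le\sos_\Delta(T)^{1/(2\ell)}\le n^{1/\ell}\alpha$.
\end{proof}

\section{Approximating general tensor norms}\label{sec:tensors}

The spectral norm of a general tensor does not multiply under tensor powers. We use the following substitute, proved in Sections~\ref{sec:pairing} and~\ref{sec:sparse}.

\begin{prop}\label{prop:single}
Every $T\in(\rr^n)^{\otimes k}$ satisfies $\norm{T}_\as^2\le2^{k/2}\max\ip{T,(R_1\otimes\dots\otimes R_k)T}$, where the maximum is over real positive semidefinite $n\times n$ matrices with $\norm{R_j}_F=1$.
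\end{prop}

\begin{theorem}\label{thm:tensor}
With $\Delta=\Delta(k,\eps)$ as in Theorem~\ref{thm:main}, every $T\in(\rr^n)^{\otimes k}$ satisfies
\[ \norm{T}\le\sos_\Delta(T)\le2^{k/4}\,n^{(k-2)/4+\eps}\,\norm{T}. \]
\end{theorem}
\begin{proof}
Expand $R_3,\dots,R_k$ in their eigenbases. This writes $\ip{T,(\bigotimes_jR_j)T}$ as a nonnegative combination of terms $\tr(R_1BR_2B^T)$, where $B$ is obtained by fixing the last $k-2$ arguments of $T$ to unit vectors. Each term is at most $\norm{B}^2\le\norm{T}^2$. The coefficients sum to $\prod_{j\ge3}\tr R_j\le n^{(k-2)/2}$. Now apply Proposition~\ref{prop:single} and Theorem~\ref{thm:main}.
\end{proof}

For an operator $0\preceq H\preceq\mathrm{Id}$ on $\cc^n\otimes\cc^n$, let $h_{\rm sep}(H)$ be the maximum of $\ip{x\otimes y,H(x\otimes y)}$ over unit vectors $x,y$.

\begin{theorem}\label{thm:bss}
For every $\eps>0$, one can compute in polynomial time a number $U$ with $h_{\rm sep}(H)\le U\le O(n^\eps)\sqrt{h_{\rm sep}(H)}$.
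\end{theorem}
\begin{proof}
Regard $T(x,y,z)=\mathrm{Re}\ip{z,H^{1/2}(x\otimes y)}$ as a real tensor, padded to dimension $2n^2$. Then $\norm{T}^2=h_{\rm sep}(H)$. Its flattening $B$, from the first two arguments to the third, has norm at most $\sqrt2$, the norm of the multiplication map $\cc\otimes_\rr\cc\to\cc$. Let $Y=R_1\otimes R_2$. Since $Y^2$ is a mixture of pure product states,
\[ \ip{T,(Y\otimes R_3)T}^2\le\norm{BYB^T}_F^2\le2\tr(BY^2B^T)\le2\norm{T}^2. \]
Take $U=\sos_\Delta(T)^2$, and apply Proposition~\ref{prop:single} and Theorem~\ref{thm:main} with error exponent $\min\{1,\eps/4\}$.
\end{proof}

\subsection{Pairing up the sites}\label{sec:pairing}

For the rest of this section $T$ is real and nonzero, but its arguments may be complex. The \emph{marginal} of a vector $X$ on a set of sites is the partial trace of $XX^*$ over everything else. A \emph{state} is a positive semidefinite matrix of trace one.

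We use the fidelity $F(\rho,\tau)=\norm{\rho^{1/2}\tau^{1/2}}_1$, the von Neumann entropy $\mathsf S$ and the relative entropy $\mathsf D$, with natural logarithms. Fidelity is monotone in each argument, and $F\ge e^{-\mathsf D/2}$ for states. Uhlmann's theorem says that a unit vector with marginal $\rho$ has inner product $F(\rho,\tau)$ with some unit vector of marginal $\tau$, provided the traced out space is at least as large as the remaining one. See \cite{Tom16} for these facts.

\begin{lemma}\label{lem:reflect}
Let $X_1,\dots,X_k$ be vectors on $N$ sites. For a set $J$ of sites, let $\rho_j$ be the marginal of $X_j$ on $J$, and put $Q_J=\ip{T^{\otimes J},(\bigotimes_j\rho_j^{1/2})T^{\otimes J}}$. Then
\[ |T^{\otimes N}(X_1,\dots,X_k)|^2\le Q_J\,Q_{J^c}. \]
\end{lemma}
\begin{proof}
Take Schmidt decompositions $X_j=\sum_s\lambda_{j,s}\,e_{j,s}\otimes e'_{j,s}$ across $J$ and $J^c$. Then
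\[ T^{\otimes N}(X_1,\dots,X_k)=\sum_{s_1,\dots,s_k}\Big(\prod_j\lambda_{j,s_j}\Big)\,T^{\otimes J}(e_{1,s_1},\dots,e_{k,s_k})\;T^{\otimes J^c}(e'_{1,s_1},\dots,e'_{k,s_k}). \]
Apply Cauchy--Schwarz with the weights $\prod_j\lambda_{j,s_j}$.
\end{proof}

Note that $Q_J$ is itself a value of $T^{\otimes2|J|}$. The arguments are the matrices $\rho_j^{1/2}$, read as vectors on $J$ and a mirror copy of $J$. They have lengths $\norm{X_j}$.

The second ingredient concerns vectors generated by a reversible chain. Let $C_{ab}$, for $a,b\in[n]$, be $K\times K$ matrices. Suppose that $\Theta(y)=\sum_{a,b}C_{ab}\,y\,C_{ab}^*$ is a positive semidefinite contraction for the Frobenius inner product. Suppose also that $\Theta(\Lambda)=\Lambda$, where $\Lambda\succeq0$ and $\norm{\Lambda}_F=1$. The matrices
\begin{equation}\label{eq:chain}
\Gamma_{a_1\dots a_{2s}}=\Lambda^{1/2}\,C_{a_1a_2}C_{a_3a_4}\cdots C_{a_{2s-1}a_{2s}}\,\Lambda^{1/2}
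\end{equation}
form a vector $\Gamma$ on $2s$ sites and two boundary indices. Its squared length is $\tr(\Lambda\,\Theta^s(\Lambda))=1$.

\begin{lemma}\label{lem:sparse}
For every $n$ and $\delta>0$ there is $L_0$, independent of $K$ and of the matrices, such that the following holds for all large $s$. There are a set $J$ of at least $s/L_0$ odd sites, and a state $\tau$ that is a product over the sites of $J$, such that the marginal of $\Gamma$ on $J$ has fidelity at least $e^{-\delta|J|}$ with $\tau$.
\end{lemma}

\begin{proof}[Proof (of Proposition~\ref{prop:single})]
Consider tuples $(X_1,\dots,X_k)$ of vectors of length at most one, on an even number $N$ of sites. Call a tuple \emph{$j$-paired} if there is a single perfect matching of the sites along which each of $X_1,\dots,X_j$ is a product of two-site vectors. Let $\nu_j$ be the supremum of $|T^{\otimes N}(X_1,\dots,X_k)|^{1/N}$ over all $N$ and all $j$-paired tuples. Then $0<\nu_j\le\norm{T}_F$ and $\nu_0\ge\norm{T}_\as$.

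By Lemma~\ref{lem:reflect} with $N=2$, we have $\nu_k^2\le\max\ip{T,(\bigotimes_j\sigma_j^{1/2})T}$ over complex states $\sigma_j$. Now $\sigma_j\preceq\sigma_j+\bar\sigma_j=2\,\mathrm{Re}\,\sigma_j$, and the square root is operator monotone. So $\nu_k^2$ obeys the claimed bound. It remains to prove $\nu_{j-1}\le\nu_j$ for each $j$. Fix $\delta>0$ and $0<w<\nu_{j-1}$.

\emph{Step 1: extracting one site.}
Take a $(j-1)$-paired tuple of unit vectors whose value has modulus at least $w^N$. Order the sites so that the pairs are $(1,2),(3,4),\dots$. For a family of matrices $V=(V_a)_{a\in[n]}$, write $\Psi_V(y)=\sum_aV_ayV_a^*$. Norms and adjoints of such maps refer to the Frobenius inner product.

Let $X$ be one of the vectors. For $0\le l\le N$, let $\Lambda_l$ be the diagonal matrix of its nonzero Schmidt coefficients across the cut after site $l$. Expand the left Schmidt vectors at cut $l$ in terms of those at cut $l-1$ and the standard basis of site $l$. This gives matrices $U_a^{(l)}$ with
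\[ X_{a_1\dots a_N}=U^{(1)}_{a_1}\cdots U^{(N)}_{a_N},\qquad\sum_aU_a^{(l)*}U_a^{(l)}=\mathrm{Id},\qquad\sum_aU_a^{(l)}\Lambda_l^2U_a^{(l)*}=\Lambda_{l-1}^2. \]
Put $V_a^{(l)}=\Lambda_{l-1}^{-1/2}U_a^{(l)}\Lambda_l^{1/2}$. Since $\Lambda_0=\Lambda_N=1$, these matrices have the same product. The map $\Psi=\Psi_{V^{(l)}}$ satisfies $\Psi(\Lambda_l)=\Lambda_{l-1}$ and $\Psi^*(\Lambda_{l-1})=\Lambda_l$. Thus $\Psi\Psi^*$ preserves positivity and fixes a positive definite matrix, so its powers are bounded. As it is self-adjoint, $\norm{\Psi}=1$.

Do this for every $X_i$ with $i\ne j$, calling the matrices $V^{i,(l)}_a$, and define
\[ Z^{(l)}_{a_j}=\sum_{(a_i)_{i\ne j}}T_{a_1\dots a_k}\bigotimes_{i\ne j}V^{i,(l)}_{a_i}. \]
If we leave the $j$th argument of $T^{\otimes N}$ free, we get the vector with entries $Z^{(1)}_{b_1}\cdots Z^{(N)}_{b_N}$. Its squared length is $\Psi_{Z^{(1)}}\cdots\Psi_{Z^{(N)}}(1)$, and this is at least $w^{2N}$. So for some $l$ we have $\mu:=\norm{\Psi_{Z^{(l)}}}^{1/2}\ge w$. Fix this $l$ and drop it from the notation.

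For $i<j$, the vector $X_i$ has Schmidt rank one across every even cut. Hence the $V_a^i$ with $i<j$ are all row vectors or all column vectors. Replacing every $V^i_a$ and $Z_a$ by its adjoint if necessary, we may assume they are rows. This preserves the definition of $Z$ because $T$ is real.

\emph{Step 2: building a reversible chain.}
Put $C_{ab}=\mu^{-2}Z_aZ_b^*$, a matrix of some size $K\times K$. Then $\Theta=\mu^{-4}\Psi_Z\Psi_Z^*$ is positive semidefinite with norm one. The limit of its powers is a nonzero map that preserves positivity, so it does not annihilate the identity matrix. Normalizing the image of the identity gives a fixed point $\Lambda\succeq0$. Define $\Gamma$ by \eqref{eq:chain}.

Take $J$ and $\tau$ from Lemma~\ref{lem:sparse}. By Uhlmann's theorem there is a unit vector $\Gamma'$ with marginal $\tau$ on $J$ and $|\ip{\Gamma',\Gamma}|\ge e^{-\delta|J|}$.

Each boundary index is a tuple with one component for every $i\ne j$. For a pair $(x,y)$ of boundary indices and $i\ne j$, let $Y_i$ be the vector on $2s$ sites formed by the $(x_i,y_i)$ entries of the products $V^i_{a_1}V^{i*}_{a_2}\cdots V^i_{a_{2s-1}}V^{i*}_{a_{2s}}$. It has length at most one, because $\norm{\Psi_{V^i}}=1$. For $i<j$ it is a product along the pairs $(1,2),(3,4),\dots$.

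Let $Y_j$ be formed by the complex conjugates of the $(x,y)$ entries of $\Lambda^{1/2}\Gamma'_{a_1\dots a_{2s}}\Lambda^{1/2}$. Since $\Lambda\preceq\mathrm{Id}$, its marginal on $J$ is at most $\bar\tau$. By construction, $\mu^{2s}\ip{\Gamma',\Gamma}$ is the sum of $T^{\otimes2s}(Y_1,\dots,Y_k)$ over all $(x,y)$. So for some $(x,y)$,
\[ |T^{\otimes2s}(Y_1,\dots,Y_k)|\ge K^{-2}w^{2s}e^{-\delta|J|}. \]

\emph{Step 3: reflecting.}
Apply Lemma~\ref{lem:reflect} to this tuple and the set $J$. The set $J$ contains at most one site of each pair. So for $i<j$, the marginal of $Y_i$ on $J$ is a product over sites. Replacing the marginal of $Y_j$ by the product state $\bar\tau$ can only increase $Q_J$. The resulting tuple is $j$-paired, with each site matched to its mirror copy. Hence $Q_J\le\nu_j^{2|J|}$.

On $J^c$, the marginal of $Y_i$ for $i<j$ is a product of rank one matrices on the intact pairs and of matrices on single sites. So the reflected tuple is $(j-1)$-paired: the intact pairs and their mirror copies stay matched, and every other site is matched to its mirror copy. Hence $Q_{J^c}\le\nu_{j-1}^{4s-2|J|}$. Combining the three bounds gives
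\[ \frac{\nu_j}{\nu_{j-1}}\ge e^{-\delta}K^{-2/|J|}\Big(\frac w{\nu_{j-1}}\Big)^{2s/|J|}\ge e^{-\delta}K^{-2/|J|}\Big(\frac w{\nu_{j-1}}\Big)^{2L_0}. \]
Let $s\to\infty$. Then let $w\to\nu_{j-1}$, which is allowed because $L_0$ depends only on $n$ and $\delta$. Finally let $\delta\to0$.
\end{proof}

\subsection{Sparse marginals of a reversible chain}\label{sec:sparse}

We will show that everything the distant past reveals about a site can be learned by measuring a few other sites.

\begin{proof}[Proof (of Lemma~\ref{lem:sparse})]
We use a large integer $r$ and a much larger integer $B$, both depending only on $n$ and $\delta$. Write $\ip{O}=\ip{\Gamma,O\Gamma}$. Let $\mathcal F$ be an orthonormal basis of the Hermitian $n\times n$ matrices. Below, $g$ always denotes a Hermitian operator of norm at most one.

\emph{Choosing the spacing.}
Call the sites $2c-1$ and $2c$ the $c$th cell. Let $g$ act on the first $c$ cells, and let $f\in\mathcal F$ act on the odd site of cell $c+d$, where $d\ge1$. Then
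\[ \ip{gf}=\tr\big(y_g\,\Theta^{d-1}(u_f)\big),\quad y_g=\sum_{\alpha,\alpha'}g_{\alpha'\alpha}C_{\alpha'}^*\Lambda C_\alpha,\quad u_f=\sum_{a,a',b}f_{a'a}C_{ab}\Lambda C_{a'b}^*. \]
Here $C_\alpha$ is the product of matrices along a word $\alpha$ on the first $c$ cells. The maps $g\mapsto y_g$ and $f\mapsto u_f$ preserve positivity and send the identity to $\Lambda$. So $y_g$ and $u_f$ lie between $-\Lambda$ and $\Lambda$, and have Frobenius norm at most one.

The spectrum of $\Theta$ lies in $[0,1]$. Hence for $d\le d'$,
\[ \norm{\Theta^{d-1}u_f-\Theta^{d'-1}u_f}_F^2\le\norm{\Theta^{d-1}u_f}_F^2-\norm{\Theta^{d'-1}u_f}_F^2. \]
The sum $\sum_f\norm{\Theta^{d-1}u_f}_F^2$ is at most $n^2$ and does not increase with $d$. So for some $L\le(2B)^{n^2r^2}$, it drops by at most $r^{-2}$ between $d=L$ and $d=2BL$.

Mark the odd sites of the cells $L,2L,3L,\dots$, and number them $1,2,\dots$. Write $f_i$ for $f$ acting on marked site $i$. For $g$ acting on the marked sites before $i$, the choice of $L$ gives
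\begin{equation}\label{eq:plateau}
|\ip{gf_i}-\ip{gf_{i'}}|\le1/r\qquad(i\le i'<i+2B).
\end{equation}
The number $\ip{f_if_{i'}}$ depends only on $|i-i'|$. So for each $f$, these numbers with $0<|i-i'|\le2B$ lie in an interval of length $1/r$.

\emph{Measuring a few sites.}
Cut the marked sites into blocks of $B$ consecutive ones, and discard the last full block and any remainder. In each block, measure the first $rn^2$ sites: for each $f\in\mathcal F$, measure $r$ of them in an eigenbasis of $f$. Let $J$ be the set of the other sites in the blocks, and let $b$ be the total number of measured sites. We take $B$ so large that $B\ge4rn^2$ and $b\ln n\le\delta|J|/2$. Then $|J|\ge s/(2L)$ for large $s$, so we may put $L_0=2(2B)^{n^2r^2}$.

Fix $i\in J$. Let $m_f$ be the average of $f$ over its $r$ measured sites in the block of $i$, and let $m_f'$ be the average of $f_i,\dots,f_{i+r-1}$. Expand $\norm{(m_f-m_f')\Gamma}^2$ into two-point terms. Their coefficients $\pm r^{-2}$ sum to zero, so we may subtract $\ip{f_1f_2}$ from every term. The diagonal terms and the other terms then each contribute at most $4/r$. With \eqref{eq:plateau}, we get
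\begin{equation}\label{eq:predict}
|\ip{g(f_i-m_f)}|\le1/r+\sqrt{8/r}\le4/\sqrt r
\end{equation}
for every $g$ on the marked sites before $i$.

Let $\omega_i$ be the state of the marked sites $1,\dots,i$ after the measurements. It is block diagonal in the outcomes. If $\sigma$ is a matrix that depends on the outcomes before $i$, we form $\omega_{i-1}\otimes\sigma$ separately for each outcome. Put $\hat\sigma=\sum_fm_ff$, where $m_f$ now denotes the observed average. Applying \eqref{eq:predict} to block diagonal $g$ gives
\[ \norm{\omega_i-\omega_{i-1}\otimes\hat\sigma}_1\le\sum_f\norm{f}_1\cdot4/\sqrt r\le4n^{5/2}/\sqrt r=:\xi. \]
Let $\sigma_i$ be the state of site $i$ conditioned on the outcomes before $i$. Taking a partial trace shows that the expected value of $\norm{\sigma_i-\hat\sigma}_1$ is at most $\xi$. Thus $\norm{\omega_i-\omega_{i-1}\otimes\sigma_i}_1\le2\xi$.

By the Alicki--Fannes theorem \cite{AF04}, the conditional entropy of an $n$-dimensional system is uniformly continuous in trace norm, with a modulus that does not depend on the dimension of the conditioning system. So if $r$ is large in terms of $n$ and $\delta$,
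\begin{equation}\label{eq:cmi}
\mathsf S(i\mid\text{outcomes before }i)-\mathsf S(i\mid1,\dots,i-1)\le\delta/2,
\end{equation}
where both entropies refer to $\omega_i$.

\emph{From entropy to fidelity.}
Let $\omega=\bigoplus_o\omega^{(o)}$ be the state of all sites in the blocks after the measurements, where $o$ ranges over the $n^b$ outcomes. Put $\tau(o)=\bigotimes_{i\in J}\sigma_i$ and $\pi=\bigoplus_on^{-b}\tau(o)$. Then
\[ \mathsf D(\omega\|\pi)=b\ln n+\sum_{i\in J}\mathsf S(i\mid\text{outcomes before }i)-\mathsf S(\omega). \]
Expand $\mathsf S(\omega)$ by the chain rule. The measured sites are classical, so their terms are nonnegative. By \eqref{eq:cmi}, $\mathsf D(\omega\|\pi)\le\delta|J|$.

The marginal $\rho$ of $\Gamma$ on $J$ equals $\sum_o\omega^{(o)}$, and so dominates each $\omega^{(o)}$. Therefore
\[ e^{-\delta|J|/2}\le F(\omega,\pi)=n^{-b/2}\sum_oF(\omega^{(o)},\tau(o))\le n^{b/2}\max_oF(\rho,\tau(o)). \]
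Since $n^{b/2}\le e^{\delta|J|/4}$, one of the product states $\tau(o)$ has the required fidelity.
\end{proof}

\section{An Application -- Robust mean estimation}\label{sec:robust}

Certificates for moment bounds are a standard route to robust estimators \cite{HT26}. We combine ours with the filtering method described in \cite{DK23}, counting arithmetic operations and calls to the semidefinite program.

\begin{theorem}\label{thm:robust}
Fix an even $p\ge2$ and $\eps>0$, and let $\delta\le1/256$. We are given $a_1,\dots,a_m\in\rr^n$. Suppose that an unknown set $G$ of at least $(1-\delta)m$ of these points has mean $\mu$ and satisfies $\frac1m\sum_{i\in G}\ip{a_i-\mu,x}^p\le1$ for all unit $x$. Then we can find in polynomial time a point within distance $10n^\eps\delta^{1-1/p}$ of $\mu$.
\end{theorem}
\begin{proof}
We keep weights $w_i\in[0,1]$, initially $1$, with the invariant $\sum_{i\in G}(1-w_i)\le\sum_{i\notin G}(1-w_i)$. The right side is at most $\delta m$. Let $\mu_w$ be the weighted mean. Find a feasible $\pE$ in a single vector variable $x$ that maximizes
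\[ U^p=\frac1m\sum_iw_iz_i,\qquad z_i=\pE\ip{a_i-\mu_w,x}^p\ge0. \]
The definitions of $\mu$ and $\mu_w$ give
\[ \Big(\sum_{i\in G}w_i\Big)(\mu-\mu_w)=\sum_{i\in G}(1-w_i)(a_i-\mu)-\sum_{i\notin G}w_i(a_i-\mu_w). \]
Take the inner product with a unit vector and apply H\"older's inequality to both sums on the right. Since $\sum_{i\in G}w_i\ge m/2$, we get $\norm{\mu-\mu_w}\le2\delta^{1-1/p}(1+U)$. If $U\le4n^\eps$, output $\mu_w$.

Otherwise $n^\eps\le U/4$ and $\norm{\mu-\mu_w}\le U/4$. The binary form $2^{p-1}(y^p+y'^p)-(y+y')^p$ is nonnegative, hence a sum of squares. We use this with (F4) and the bound on $\sos_\Delta$ from the proof of Theorem~\ref{thm:matrix}, applied to the rows $m^{-1/p}(a_i-\mu)$ for $i\in G$. The result is
\[ \frac1m\sum_{i\in G}w_iz_i\le2^{p-1}\big(n^{\eps p}+\norm{\mu-\mu_w}^p\big)\le(U/2)^p\le U^p/2. \]
Multiply each $w_i$ by $1-z_i/z_{\max}$, where $z_{\max}$ is the largest $z_i$ with $w_i>0$. At most half of the removed weight comes from $G$, so the invariant persists. One more weight becomes zero, so there are at most $m$ rounds.
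\end{proof}

\section{Evidence of inapproximability for other exponents}\label{sec:hard}

Mao and Wein \cite{MW21} study the following detection problem, which we rescale. Under the null hypothesis, $A\in\rr^{m\times n}$ has independent standard Gaussian entries. Under the planted hypothesis, the first column is replaced by a vector $y$, and the matrix is then multiplied on the right by a random orthogonal matrix. The entries of $y$ are independent. Each is drawn from $N(0,1/\rho)$ with probability $\rho$, and is zero otherwise.

They prove that low-degree polynomials fail to distinguish the two cases when $n\rho$ exceeds $\sqrt m$ by a large enough polylogarithmic factor. Hardness for all polynomial time algorithms is a conjecture, so the next statement is only conditional evidence.

\begin{prop}
Let $2<p<4$ and $\beta=1/p-1/4$. There is $c>0$ such that an $n^c$ approximation for the $2\mapsto p$ norm solves the detection problem with $n=\lfloor m^{2/p}\rfloor$ and $\rho=m^{-\beta}$. For these parameters, $n\rho=\Theta(m^{1/2+\beta})$.
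\end{prop}
\begin{proof}
In the null case, Chevet's inequality \cite{Ver18} gives $\mathbb E\norm{A}_{2\mapsto p}=O(\sqrt n+m^{1/p})=O(m^{1/p})$. So with high probability the norm is at most $m^{1/p}\log m$. In the planted case, with high probability
\[ \norm{A}_{2\mapsto p}\ge\norm{y}_p=\Omega\big(m^{1/p}\rho^{1/p-1/2}\big). \]
Since $n\le m$, any $c<\beta(1/2-1/p)$ separates the two cases.
\end{proof}

\end{document}
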